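\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\pf}{\noindent\textit{Proof.} }
\newcommand{\pfl}{\noindent\textit{Proof of lemma.} }
\newcommand{\done}{\hfill$\Box$\medskip}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tW}{\widetilde W}

\title{Hierarchical $O(N)$ Model at Criticality:\\ Triviality and Universality for Every $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The renormalization group (RG) trajectory of the hierarchical $O(N)$ model, started at the uniform measure on a sphere, is studied for every finite $N\geq1$, every dimension $d>2$ and every block size $L^d$, including the limit $L\downarrow1$. There is a unique critical temperature, and the critical trajectory converges. For $d\geq4$ the limit is Gaussian, and at $d=4$ we find the leading logarithmic correction. For $2<d<4$ the limit is a non--Gaussian fixed point. It is unique in a class defined by correlation inequalities, and it is the same for all bounded spins satisfying two convexity conditions. The proofs rest on the parabolic maximum principle and need neither a small parameter nor a computer.
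\end{abstract}

\section{Introduction and Statement of Results}

Marchetti, Conti and Guidi \cite{MCG} proved that the critical RG trajectory of the four--dimensional hierarchical $O(N)$ model converges to the Gaussian fixed point, once the two limits $L\downarrow1$ and $N\to\infty$ have been taken. Here we dispense with both limits and determine the fate of the critical trajectory in every dimension $d>2$.

\head{Motivation}
Near the Gaussian fixed point the hierarchical RG is well understood \cite{BS,GK1,K,BBS}. Spins of fixed length start far from that point. For them, at $d=4$ and $L^d=2$, convergence was proved for $N=1$ by Hara, Hattori and Watanabe \cite{HHW}, with computer assistance, and for sufficiently large $N$ by Watanabe \cite{W}. Both proofs follow the trajectory until it enters a perturbative region, and neither covers the XY or the Heisenberg model. They also use the Lee--Yang property, which is not available as $L\downarrow1$. For this reason finite $N$ was left open in \cite{MCG}.

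Below four dimensions, non--Gaussian fixed points have been constructed for $d$ near $4$ or $N$ large \cite{BS,CE,GK2}, for $d=3$ and $N=1$ with computer assistance \cite{KW}, and for $N=1$ in the limit $L\downarrow1$ \cite{F}. We know of no earlier proof that the critical Ising, XY or Heisenberg trajectory converges to one of them. Non--perturbative results for related models, obtained by other methods, include \cite{AD} for the Ising model on $\mathbb Z^4$ and \cite{H} for hierarchical percolation.

\head{The model}
Let $\sigma\neq\delta_0$ be an $O(N)$ invariant probability measure on $\mathbb R^N$ with compact support, let $\sigma_0$ be its dilation by $\sqrt{\beta N}$, and put $\gamma=d+2$. The equilibrium measure of $L^{dK}$ spins is proportional to
\[
\exp\Big\{\frac{L-1}{2}\sum_{k=1}^K L^{-\gamma k}\sum_{\Lambda}\Big|\sum_{i\in\Lambda}\xi_i\Big|^2\Big\}\prod_i d\sigma_0(\xi_i),
\]
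where $\Lambda$ runs over the hierarchical blocks of $L^{dk}$ sites.

Let $m(r)=\partial_r\ln\int e^{r\xi\cdot e_1}d\sigma(\xi)$. We call $\sigma$ \emph{admissible} if $m$ is concave on $r\geq0$ (the GHS inequality) and $m(r)/r$ is a convex function of $r^2$. The uniform measure on the unit sphere is admissible (Proposition \ref{ineq}). Hence so are the projections to $\mathbb R^N$ of uniform measures on higher dimensional spheres, such as the uniform measure on the ball.

\head{Recursion relations}
Let $\sigma_k$ be the law of the total spin of $L^{dk}$ sites divided by $L^{\gamma k/2}$, and let $F_k(h)=\int\exp(h\cdot\xi/\sqrt{L+1})\,d\sigma_k(\xi)$. The RG transformation is
\begin{equation}\label{rec}
F_k=\mathrm{const}\cdot e^{(L^2-1)\Delta/2}\big[F_{k-1}(L^{-\gamma/2}\,\cdot\,)^{L^d}\big].
\end{equation}
For any real $L>1$ put $\T=\{k\ln L:k=0,1,\dots\}$ and
\[
a(t)=e^{dt}L^{-dk}\qquad\text{for }(k-1)\ln L<t\leq k\ln L .
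\]
Thus $a$ is periodic, $L^{-d}\le a\leq1$, and $a=1$ on $\T$. Consider the initial value problem
\begin{gather}
W_t=a\Delta W+|\nabla W|^2-\frac\gamma2h\cdot\nabla W+dW-a\Delta W(t,0),\label{W}\\
W(0,h)=\ln\int e^{\sqrt B\,h\cdot\xi}\,d\sigma(\xi),\qquad B=\frac{\beta N}{L+1}.\label{W0}
\end{gather}
Set $\tau=(1-e^{-2t})/2$ and $\tW(\tau,h)=e^{-dt}W(t,e^{\gamma t/2}h)$. Up to a function of $\tau$ alone,
\begin{equation}\label{HJ}
\tW_\tau=\varepsilon\Delta\tW+|\nabla\tW|^2,\qquad\varepsilon=ae^{-dt}.
\end{equation}
During the $k$--th step $\varepsilon=L^{-dk}$ is constant, so $\exp(\tW/\varepsilon)$ solves a heat equation. The step has $\tau$--length $(L^2-1)L^{-2k}/2$, and comparison with (\ref{rec}) gives $F_k=\exp W(k\ln L,\cdot)$.

\head{Local potential approximation}
For $L=1$ we put $a\equiv1$ and $\T=[0,\infty)$. Then (\ref{W}) is the $L\downarrow1$ equation of \cite{MCG} at finite $N$, whose unknown is $U(t,z)=-W(t,i\sqrt2z)$. All $L\geq1$ are treated together below.

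\head{Limit theorems}
Let $N\geq1$, $L\geq1$, $d>2$, and let $\sigma$ be admissible. Theorems \ref{phase}, \ref{gauss} and \ref{WF} say that there is a unique critical $\beta_c$, and that at $\beta=\beta_c$
\[
\lim_{\T\ni t\to\infty}W(t,h)=
\begin{cases}|h|^2/2&\text{if }d\geq4,\\ W_*(h)&\text{if }2<d<4,\end{cases}
\]
with all derivatives, uniformly on compact sets. The fixed point $W_*$ is not quadratic and does not depend on $\sigma$. When $L^d\geq2$ is an integer, it follows that $\sigma_k$ converges weakly and with all its moments. For $L=1$ and $d\geq4$ we obtain $U(t,z)\to|z|^2$ for each finite $N$, which is the conclusion of \cite{MCG} without the limit $N\to\infty$.

\head{Maximum principles}
Several of our tools are known. The link between the GHS inequality and parabolic equations appears in \cite{EN}. The Legendre transform of the flow is used in \cite{W,MCG} and in the physics literature \cite{Mo}. Hamilton--Jacobi majorants come from \cite{BK}, and counting sign changes is Sturm's method in the form given by Matano \cite{Ma}.

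The two main new steps are the following. First, the second derivative of the effective potential with respect to the squared field obeys a maximum principle at any coupling strength. This gives triviality. Second, when a perturbation is divided by the temperature derivative of the trajectory, the slope of the quotient admits an explicit decaying supersolution. This gives universality.

\head{Outline}
Section \ref{S2} establishes the inequalities preserved by the flow and locates the critical point. Section \ref{S3} treats $d\geq4$ and Section \ref{S4} treats $2<d<4$. Section \ref{S5} lists what remains open.

\section{The Critical Temperature}\label{S2}

\noindent\textbf{The radial equation.}
Put $n=N-1$, $r=|h|$ and $x=r^2/2$. A prime denotes $\partial_x$. Define
\begin{gather*}
M=W_r,\qquad p=W'=M/r,\qquad q=-p',\\
\chi=M_r=p-2xq,\qquad g=-\chi'=3q-2xp''.
\end{gather*}
The operator
\[
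\cL_m=a(2x\partial_x^2+m\partial_x)+(4p-\gamma)x\partial_x
\]
is the radial part of $a\Delta+(2p-\gamma/2)h\cdot\nabla$ in $\mathbb R^m$. Equation (\ref{W}) becomes
\begin{equation}\label{p}
p_t=\cL_{N+2}\,p+2p(p-1),
\end{equation}
and the Gaussian fixed point is $p\equiv1$. The magnetization per site $\tM=\tW_r=e^{-(d-2)t/2}M(t,e^{\gamma t/2}r)$ satisfies
\begin{equation}\label{burg}
\tM_\tau=\varepsilon\big(\tM_{rr}+n(\tM/r)_r\big)+2\tM\tM_r .
\end{equation}

We use standard parabolic theory \cite{Li}, one step of $a$ at a time. If the derivatives of positive order of the initial function are bounded, as they are in (\ref{W0}), then (\ref{HJ}) has a unique global solution with the same property on bounded $t$--intervals. It depends smoothly on parameters, and $\sup|\nabla\tW|$ does not increase.

The \emph{maximum principle} means the following. Suppose that $u$ grows at most polynomially, $u(0,\cdot)\geq0$, and $u_t\geq\cL_mu+c_1xu'+c_2u$ with $c_1,c_2$ bounded. Then $u\geq0$, and $u>0$ for $t>0$ unless $u(0,\cdot)\equiv0$. Nonnegativity is also preserved by systems of such inequalities coupled through bounded nonnegative coefficients.

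\head{Invariant inequalities}
Differentiation of (\ref{p}) gives
\begin{align}
q_t&=\cL_{N+4}\,q+(6p+2\chi-d-4)q,\label{q}\\
p''_t&=\cL_{N+6}\,p''+(6p+6\chi-2d-6)p''+12q^2,\\
\chi_t&=\cL_{N}\,\chi+2(\chi-1)\chi+2naq,\\
g_t&=\cL_{N+2}\,g+(2p+6\chi-d-4)g+2nap''.\label{g}
\end{align}
We also need
\[
f=-(\Delta W)'=g+nq,\quad v=\tfrac12(|\nabla W|^2)'=p\chi,\quad S=-\tfrac12(|D^2W|^2)'=\chi g+npq .
\]
Let $\cD=\partial_t-\cL_{N+2}-2(p+\chi-1)$ be the linearization of (\ref{p}), and let $\cD_0=\partial_t-\cL_N-d$, so that $(\cD_0u)'=\cD u'$. From (\ref{W}),
\[
\cD_0\Delta W=2|D^2W|^2-\gamma\Delta W,\qquad \cD_0|\nabla W|^2=-2a|D^2W|^2-2|\nabla W|^2 .
\]
This gives the first two of the identities
\begin{equation}\label{D}
\cD f=4S-\gamma f,\qquad\cD v=2aS-2v,\qquad\cD(xq)=-af .
\end{equation}
For the third, note that $p(t,x/\kappa)$ solves (\ref{p}) with $\kappa a$ in place of $a$, and differentiate at $\kappa=1$.

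A solution of (\ref{p}), smooth in $x$, is called \emph{regular} if for all $t\geq0$
\begin{equation}\label{reg}
\chi>0,\quad q>0,\quad p''\geq0,\quad g\geq0,\quad j:=2v-af\geq0,\quad p(t,\infty)=0 .
\end{equation}
For such a solution $\chi\le p$, $2xq\leq p$ and $\theta:=g/q\in[0,3]$. The inequality $j\geq0$ says that $\tM$ is nondecreasing in $\tau$.

\begin{proposition}\label{ineq}
The uniform measure on the sphere is admissible, with $g(0,\cdot)>0$. For every admissible $\sigma$ and every $\beta>0$ the solution is regular.
\end{proposition}

\pf For the sphere, $e^{W(0,\cdot)}=\prod_i(1+x/x_i)$ with $x_i>0$, because the zeroes of $J_{N/2-1}$ are real. Hence $p=\sum_i(x+x_i)^{-1}$ is convex and $q>0$. Moreover
\begin{equation}\label{ric}
\Delta W+|\nabla W|^2=\chi+np+2xp^2=B\qquad(t=0),
\end{equation}
so $g=2p\chi-nq$. This is positive if $n=0$. If $n\geq1$, then $g(0)=3q(0)>0$. At a first zero of $g$ we would have $p''=3q/2x$ and $4x\chi=2nxq/p\leq n$. This gives $g'=np''-2q\chi>0$, which is impossible.

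Now let $\sigma$ be admissible and $t=0$. Then $\chi$ is a positive variance. Since $p$ is positive, convex and tends to $0$, we have $q>0$. The function $\Delta W+|\nabla W|^2$ is the mean of $B|\xi|^2$ in the field $h$. Conditioning on $|\xi|$ shows that its $r$--derivative is a covariance of two increasing functions of $|\xi|$. So $j\geq0$.

The maximum principle, applied to (\ref{q})--(\ref{g}) in turn, propagates the first four inequalities. By (\ref{D}), $\cD j=-2j+(d\cdot a-\dot a)f\geq-2j$ between the jumps of $a$. At a jump $a$ decreases, so $j$ does not. Finally, $M(t,\cdot)$ is bounded, so $p(t,\infty)=0$. \done

\head{Main result}
Put $X_*=(N+2)/(d-2)$. A solution is \emph{critical up to time $T$} if
\begin{equation}\label{crit}
p(t,0)\geq1\geq p(t,X_*)\qquad\text{for }0\leq t\leq T,
\end{equation}
and \emph{critical} if this holds for all $T$.

\begin{theorem}\label{phase}
Let $N\geq1$, $L\geq1$, $d>2$, and let $\sigma$ be admissible. The solution is critical for exactly one value $\beta_c\in(0,\infty)$. For $\beta<\beta_c$ the fluctuations are normal: $W(t,e^th)\to c(\beta)|h|^2/2$ with $0<c(\beta)<\infty$. For $\beta>\beta_c$ there is spontaneous magnetization: $\lim_{r\downarrow0}\lim_{t\to\infty}\tM>0$. For the sphere,
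\begin{equation}\label{bc}
1-\frac1N\leq\frac{\beta_c}{\beta_\infty}\leq1+\frac2N,\qquad\beta_\infty=(L+1)\frac{L^d-1}{L^d-L^2}.
\end{equation}
\end{theorem}

\begin{remark}
At $L=1$, $\beta_\infty$ stands for its limit $2d/(d-2)$, the critical value found in \cite{MCG}.
\end{remark}

\noindent\textbf{Proof.} For any regular solution, $p_t\leq2p(p-1)$ at $x=0$, with strict inequality. Hence the condition $p(t,0)<1$ persists once it holds, and then $p(t,0)=O(e^{-2t})$. It also follows that a critical regular solution has $p(t,0)>1$.

While $p(t,0)>1$, let $x_0(t)$ be the point where $p=1$. By (\ref{p}),
\begin{equation}\label{x0}
\dot x_0=(d-2)x_0-a\,\big(n+\theta(t,x_0)\big).
\end{equation}
Since $0\leq\theta\leq3$, the condition $p(t,X_*)>1$ also persists, and then $x_0\asymp e^{(d-2)t}$.

The difference $\delta=p_2-p_1$ of two solutions satisfies
\begin{equation}\label{diff}
\delta_t=\cL_{N+2}\,\delta+2(p_1+\chi_2-1)\delta,
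\end{equation}
where $\cL_{N+2}$ is formed with $p_1$. The initial function increases strictly from $0$ to $\infty$ with $\beta$, so $p$ is strictly increasing in $\beta$ at all times. The values of $\beta$ for which $p(t,0)<1$ at some time, and those for which $p(t,X_*)>1$ at some time, therefore form two disjoint nonempty open intervals. Every remaining value is critical, and there is at least one.

\head{Compactness}
Let $p$ be regular and critical up to time $T$. Since $M$ increases with $r$, we have $M\leq\max(r,\sqrt{2X_*})$. The equation for $\nabla W$ is thus a linear equation with locally bounded coefficients. Interior estimates, in the time $\int a\,dt$, bound every $x$--derivative of $p$ on compact sets, uniformly for $1\leq t\leq T$. By (\ref{reg}), $p$ and $q$ are largest at $x=0$, and $g/\chi\leq2p/a$. Hence
\begin{equation}\label{apriori}
p,\ q,\ g/\chi\leq C,\qquad\chi\geq e^{-Cx}\qquad(0\leq t\leq T,\ x\geq0),
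\end{equation}
with $C$ independent of $T$.

If $p$ is critical and $\T\ni t_i\to\infty$, a subsequence of $p(t_i+\cdot,\cdot)$ converges locally uniformly with all $x$--derivatives. We call the limit a \emph{limit solution}. It satisfies (\ref{p}), (\ref{crit}), (\ref{apriori}) and the non--strict inequalities in (\ref{reg}).

\begin{lemma}\label{rigid}
Let each of $p_1,p_2$ be a critical regular solution or a limit solution. If $p_1\leq p_2$ at $t=0$, then $p_1\equiv p_2$.
\end{lemma}

\pfl Otherwise $z=(p_2-p_1)/p_1$ is positive for $t>0$. It satisfies
\[
z_t=\cL_{N+2}\,z-4a\frac{xq_1}{p_1}z'+2\chi_2z .
\]
The function $A+t-x$ is a subsolution on $\{x\leq A+t\}$ provided that
\[
1\leq(\gamma-4p_1)x-(N+2)+2\chi_2(A+t-x).
\]
For $x\geq(N+3)/(d-2)$ this holds because $p_1\leq1$. For smaller $x$ it holds by (\ref{apriori}) if $A$ is large. Thus $z\geq c(A+t-x)$ for $t\geq1$ and some $c>0$. But $z(t,0)$ is bounded. \done

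The lemma shows that $\beta_c$ is unique. Let $\beta<\beta_c$. Then $e^{2t}p(t,0)$ is bounded and has derivative $e^{2t}j(t,0)\geq0$, so it has a positive limit. By (\ref{q}) and $p''\geq0$, $q(t,0)=O(e^{-(d+4)t})$. The normal limit follows from $|W-p(t,0)x|\leq q(t,0)x^2/2$.

If $\beta>\beta_c$, then $\tM=e^{-(d-2)t/2}\sqrt{2x_0}\geq c>0$ at the point $r=e^{-\gamma t/2}\sqrt{2x_0}$, which tends to $0$.

At $\beta_c$ the solution of (\ref{x0}) is bounded, so
\begin{equation}\label{x0int}
x_0(t)=\int_t^\infty e^{-(d-2)(u-t)}a(u)\big(n+\theta(u,x_0(u))\big)\,du .
\end{equation}
Hence $nI\leq x_0(0)\leq(N+2)I$, where
\[
I=\int_0^\infty e^{-(d-2)u}a(u)\,du=\frac{1-L^{-2}}{2(L^{d-2}-1)} .
\]
For the sphere, (\ref{ric}) at $x_0(0)$ reads $B=\chi+n+2x_0(0)$ with $0<\chi\leq1$. Since $\beta_\infty=(L+1)(1+2I)$, this gives (\ref{bc}). \done

\section{Central Limit Theorem}\label{S3}

\noindent\textbf{The running coupling.}
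Let $\Gamma=rM-W$ be the Legendre transform of $W$. We regard it as a function of $\rho=M^2/2$, which is a smooth coordinate since $\rho'=v>0$. Put
\[
y=\Gamma_\rho=\frac1p,\qquad\lambda=\Gamma_{\rho\rho}=\frac{q}{p^3\chi},\qquad G=y+2\rho\lambda=\frac1\chi .
\]
Up to a function of $t$, equation (\ref{W}) reads $\Gamma_t=d\,\Gamma-(d-2)\rho y-2\rho-a(1/G+n/y)$. Two derivatives in $\rho$ give
\begin{gather}
\lambda_t+(d-2)\rho\lambda_\rho=(4-d)\lambda+aQ,\label{lam}\\
Q=\frac{2\rho\lambda_{\rho\rho}+5\lambda_\rho}{G^2}-\frac{2(3\lambda+2\rho\lambda_\rho)^2}{G^3}+n\Big(\frac{\lambda_\rho}{y^2}-\frac{2\lambda^2}{y^3}\Big).\notag
\end{gather}

\begin{proposition}\label{lower}
Let $d>2$, and let $p$ be regular with $M(0,\cdot)$ bounded. Then $\underline\lambda(t)=\min_\rho\lambda$ is positive and, for almost every $t$,
\[
\frac{d}{dt}\,\underline\lambda^{-1}\leq(d-4)\underline\lambda^{-1}+2(N+8)\,a\,p(t,0)^3 .
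\]
\end{proposition}

\pf We have $\tM(0,r)\leq\tM(\tau,r)\leq\tM(0,\infty)$. By concavity, $r\tM_r\to0$ as $r\to\infty$, uniformly in $\tau$. Hence $\lambda=y(p/\chi-1)/2\rho\to\infty$ as $x\to\infty$, locally uniformly in $t$. So the minimum is attained and is locally Lipschitz in $t$. At a minimum, including one at $\rho=0$, we have $\rho\lambda_\rho=0$, $\lambda_\rho\geq0$ and $\rho\lambda_{\rho\rho}\geq0$. Since $G\geq y\geq1/p(t,0)$, this gives $Q\geq-(18+2n)p(t,0)^3\lambda^2$. \done

\head{Main result}
Put $\bar a=(1-L^{-4})/(4\ln L)$, with $\bar a=1$ at $L=1$. This is the mean of $a$ when $d=4$.

\begin{theorem}\label{gauss}
Let $N\geq1$, $L\geq1$, $d\geq4$, let $\sigma$ be admissible, and let $\beta=\beta_c$. As a function of $x$, $W(t,\cdot)$ is holomorphic in a disc whose radius tends to infinity, and $W\to x$ uniformly on compact subsets of $\mathbb C$.

Uniformly for bounded $x\geq0$, we have $p=1+O(e^{-(d-4)t})$ if $d>4$. If $d=4$, then
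\begin{equation}\label{rate}
p(t,x)=1+\frac{1}{2(N+8)\bar a\,t}\Big(\frac{N+2}{2L^2}-x+o(1)\Big)\qquad\text{as }\T\ni t\to\infty .
\end{equation}
\end{theorem}

\begin{remark}
At $L=1$, replacing $x$ by $Nx$ and letting $N\to\infty$ in the correction term gives $(1/2-x)/2t$, as in \cite{MCG}. At $L^4=2$ the constants agree with the weak coupling recursion of \cite{W}.
\end{remark}

\noindent\textbf{Proof.} Let $m_0=\tM(0,1)$ and $\rho_1=m_0^2/8$. The concave function $\tM(\tau,\cdot)$ is at least $m_0$ at $r=1$. So its slope $e^{2t}\chi$ is at least $m_0/2$ at the point where $\tM=m_0/2$. In other words, $\lambda\leq G/2\rho\leq Ce^{(4-d)t}$ on the curve $\rho=\rho_1e^{(d-2)t}$. At a local maximum of $\lambda(t,\cdot)$, including one at $\rho=0$, we have $Q<0$. By (\ref{lam}) there is therefore a constant $\Lambda_0$ such that
\begin{equation}\label{crude}
\lambda\leq\Lambda_0e^{(4-d)t}\qquad\text{for }0\leq\rho\leq\rho_1e^{(d-2)t}.
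\end{equation}
Now $q=\lambda p^4$ at $x=0$, and
\begin{equation}\label{p1}
|p(t,x)-1|\leq q(t,0)\,|x-x_0(t)|,\qquad x_0\leq X_* .
\end{equation}
This proves the estimate for $d>4$.

\head{The borderline dimension}
Let $d=4$. We compare $\lambda$ on the region in (\ref{crude}) with $\Lambda=\mu(t)+\nu(t)\rho$, where $\mu>0$ and $\nu\rho_1e^{2t}\geq\Lambda_0$. The last condition excludes contact on the lateral boundary.

At a first contact from below we have $\lambda_\rho\leq\nu$, $\rho\lambda_\rho=\rho\nu$ and $\rho\lambda_{\rho\rho}\leq0$. Since $y(t,0)\leq1$ and $\lambda\leq\Lambda$ on $[0,\rho]$, we also have $y\leq G\leq1+3\rho\Lambda$. By (\ref{lam}), contact is impossible if
\begin{equation}\label{bar}
\dot\mu+(\dot\nu+2\nu)\rho+\frac{2(N+8)a\mu^2}{(1+3\rho\Lambda)^3}>C_0\nu\qquad(\rho\geq0),
\end{equation}
where $C_0=(N+4)\sup p^2$.

Fix $0<K<2(N+8)$, and then $\vartheta>0$ with $C_0\vartheta<L^{-4}(2(N+8)-K)$. Consider first
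\begin{equation}\label{late}
\dot\mu=-Ka\mu^2,\qquad\nu=\vartheta\mu^2,\qquad\mu\leq\mu_0 .
\end{equation}
If $2K\mu_0\leq1$, then $\dot\nu+2\nu\geq\nu$, so $\nu e^{2t}$ increases. Inequality (\ref{bar}) then follows from
\[
\vartheta\rho+2(N+8)a(1+3\rho\Lambda)^{-3}>Ka+C_0\vartheta .
\]
This is clear for $\rho>C_0+K/\vartheta$. It holds for the remaining $\rho$ if $\mu_0<1$ is small enough. Fix such a $\mu_0$.

To reach the regime (\ref{late}), take $\nu=\epsilon\leq\vartheta\mu_0^2$ constant, and let $\mu$ decrease at speed $\epsilon$ from $\Lambda_0+1$ to $\mu_0$. Inequality (\ref{bar}) is clear for $2\rho>C_0+1$, and it holds for the remaining $\rho$ if $\epsilon$ is small. Start this barrier at a time $t_0$ with $\epsilon\rho_1e^{2t_0}\geq\Lambda_0$. When $\mu$ reaches $\mu_0$, switch to (\ref{late}); the switch does not lower $\Lambda$.

It follows that $\limsup t\lambda\leq1/(K\bar a)$, uniformly for bounded $\rho$. By (\ref{p1}), $p$ and $\chi$ tend to $1$ locally uniformly. Proposition \ref{lower} now gives $\liminf t\underline\lambda\geq1/(2(N+8)\bar a)$. Since $K$ was arbitrary,
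\[
t\,q(t,x)\longrightarrow\frac1{2(N+8)\bar a}\qquad\text{locally uniformly in }x .
\]
Interior estimates for the linear equation (\ref{q}) bound $tq''$ on compact sets. Hence $tq'\to0$ and $\theta=3+2xq'/q\to3$. By (\ref{x0int}), $x_0(t)\to(N+2)I=(N+2)/2L^2$ along $\T$. Integrating $p'=-q$ from $x_0$ gives (\ref{rate}).

\head{Analytic continuation}
Let $d\geq4$ and $A_m(t)=\sup_h\|D^mW\|/(m-1)!$, with the norm of multilinear forms. Since $D^2W=p\,\mathrm{Id}-q\,h\otimes h$, we have $A_2=p(t,0)\to1$. Also $\|D^3W\|\leq6rq\leq6\sqrt{pq}$, so $A_3\to0$.

Differentiate (\ref{W}) $m$ times and apply the maximum principle. For $m\geq5$ this gives, in integrated form,
\begin{equation}\label{Am}
\dot A_m\leq\Big(d+m\big(2A_2-\tfrac\gamma2\big)\Big)A_m+m\sum_{\substack{i+l=m+2\\ i,l\geq3}}A_iA_l .
\end{equation}
The coefficient of $A_m$ is at most $Cm$ at all times, and at most $-m/6$ after some time $t_1$. The interpolation inequality $A_4^2\leq CA_3A_5$ and the case $m=5$ of (\ref{Am}) show that $A_5\to0$ and $A_4\to0$.

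Put $\bar A_m=\epsilon(t)^{m-2}/(100(m-2)^2)$. Since $\sum_{i+l=k}(il)^{-2}\leq7k^{-2}$, the sum in (\ref{Am}) formed with $\bar A$ is at most $0.07\bar A_m$. So $\bar A_m$ is a supersolution if $\dot\epsilon/\epsilon$ is a large constant before $t_1$ and is at least $-1/20$ afterwards.

We can choose such an $\epsilon(t)\to0$ with $A_3\leq\bar A_3$ and $A_4\leq\bar A_4$ at all times, and with $A_m(0)\leq\bar A_m(0)$ for all $m\geq3$. The last requirement can be met because the spins are bounded, so that $\nabla W(0,\cdot)$ is bounded and holomorphic in a tube around $\mathbb R^N$. By induction on $m$, $A_m\leq\epsilon(t)^{m-2}$ for all $m\geq3$. Summing the Taylor series of $W$ at the origin completes the proof. \done

\section{Non--Gaussian Fluctuations}\label{S4}

\noindent\textbf{Main result.}
A \emph{fixed point} is a solution of (\ref{p}) with $p(t+u,\cdot)=p(t,\cdot)$ for all $u\in\T$.

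\begin{theorem}\label{WF}
Let $N\geq1$, $L\geq1$ and $2<d<4$. There is exactly one regular fixed point $p_*$. Every critical regular solution satisfies $p(t,\cdot)\to p_*(0,\cdot)$ as $\T\ni t\to\infty$, with all derivatives, uniformly on compact sets. In particular this holds at $\beta=\beta_c$ for every admissible $\sigma$.
\end{theorem}

\begin{remark}
The limit $W_*=\int_0^xp_*(0,x')\,dx'$ is not Gaussian, since its fourth cumulant $3p_*'(0,0)$ is strictly negative.
\end{remark}

\noindent\textbf{Proof.} We first construct $p_*$ from the sphere. We then trap any other critical solution between two families of solutions that merge.

\head{Sign changes}
Say that a function $\delta$ is \emph{of type $(-,+)$} if there are no $x_1<x_2$ with $\delta(x_1)>0>\delta(x_2)$. This property is closed under pointwise limits.

\begin{lemma}\label{sturm}
(i) If the difference of two regular solutions is of type $(-,+)$ at $t=0$, it is so at all times. The same holds on a region $r\leq r_1e^{\gamma t/2}$ if the difference is positive on its lateral boundary.

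(ii) If $p$ is regular and $\hat p$ is the solution for the sphere at any temperature, then $p-\hat p$ is of type $(-,+)$ at all times.
\end{lemma}

\pfl (i) Suppose that $\delta(T,x_1)>0>\delta(T,x_2)$ with $x_1<x_2$. Consider the components of $\{\delta>0\}$ and $\{\delta<0\}$ in $\{t\leq T\}$ that contain these two points. By (\ref{diff}) and the maximum principle, each reaches $t=0$. (The positive one may do so along the lateral boundary.) They contain disjoint paths from $t=T$ to $t=0$. By planarity these paths arrive in the order in which they start, which contradicts the hypothesis.

(ii) At $t=0$ the function $P=\Delta W+|\nabla W|^2$ is nondecreasing, because $j\geq0$ and $a(0)=1$. By (\ref{ric}),
\[
\partial_r\big(r^ne^{W+\hat W}(M-\hat M)\big)=r^ne^{W+\hat W}(P-B).
\]
The function being differentiated vanishes at $r=0$, so it stays positive once it is positive. Now apply (i). \done

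\head{Convergence for the sphere}
Let $\hat p$ be the critical solution for the sphere. For $u\in\T$ the shift $\hat p(u+\cdot,\cdot)$ is regular. By Lemma \ref{sturm}, $\hat p(t',\cdot)-\hat p(t,\cdot)$ is of type $(-,+)$ whenever $t<t'$ lie in $\T$.

Let $p_1,p_2$ be two limit solutions of $\hat p$. Either of the two defining sequences of times can be taken to be the later one. So at $t=0$ both $p_1-p_2$ and $p_2-p_1$ are of type $(-,+)$, and the difference does not change sign. By Lemma \ref{rigid}, $p_1=p_2$.

Hence $\hat p$ converges along $\T$ to a fixed point $p_*$. Since $d<4$, Proposition \ref{lower} gives $\lambda\geq c>0$ at all times. In the limit, $q_*>0$ and $1/p_*\geq c\,xp_*^2$. Therefore $p_*$ is regular.

\head{A comparison family}
For $\kappa\geq1$ let $p^{\kappa,B}$ be the solution with initial value $p^{1,B}(0,x/\kappa)$, where $p^{1,B}$ is the solution for the sphere with parameter $B$. Initially $f=2v/\kappa$, so $j\geq0$. The proof of Proposition \ref{ineq} shows that $p^{\kappa,B}$ is regular. The next three lemmas concern this family.

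Put $s=\chi/p\in(0,1]$ and
\[
\omega=nq\Big(\frac1\chi-\frac1p\Big),\qquad E=g^2+nq^2\Big(3+s-\frac\theta s\Big).
\]
Then $0\leq\omega\leq f/\chi\leq2p/a$ and $S=\chi f+\omega v$. Using $(p-\chi)p''=q(3q-g)$ one finds $\chi'f+\omega'v=-E$. So for every positive function $\eta$,
\begin{equation}\label{key}
(S/\eta)'=\chi\,(f/\eta)'+\omega\,(v/\eta)'-E/\eta .
\end{equation}

\begin{lemma}\label{E}
$E\geq g^2$ at all times.
\end{lemma}

\pfl This is trivial if $n=0$. Let $n\geq1$. We show that $H=s(3+s)-\theta$ is positive.

We first describe large fields. Initially $\tM$ is a rescaling of the Bessel ratio $I_{N/2}(r)/I_{N/2-1}(r)=1-n/2r+O(r^{-2})$, and this expansion may be differentiated. We claim that $\partial_r^m\tM=O(r^{-m-1})$ for $m\geq1$, on bounded $t$--intervals. If this holds at lower orders, then by (\ref{burg}) $\partial_r^m\tM$ solves, on $r\geq1$, a linear equation with bounded coefficients and source $O(r^{-m-2})$. Comparison with $Ce^{C\tau}r^{-m-1}$ proves the claim. Equation (\ref{burg}) then gives $\partial_r^m\tM_\tau=O(r^{-m-2})$ for $m\geq0$. Hence
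\begin{equation}\label{symb}
M=c_0(t)-c_1(t)/r+O(r^{-2}),\qquad c_0,c_1>0,
\end{equation}
and this expansion may also be differentiated. In particular $s\to0$ and $\theta/s\to2$. So $H>0$ for large $x$, locally uniformly in $t$. Also $H(t,0)=1$.

Suppose that $H$ has a zero, and let $t_0\geq0$ be the first time this happens. By (\ref{D}), $\Phi=f/v$ satisfies
\[
\Phi_t=\cL_{N+2}\Phi+4ax\frac{v'}{v}\Phi'+(4-2a\Phi)\frac Sv-d\,\Phi .
\]
Differentiate in $x$ and use (\ref{key}) with $\eta=v$. We obtain a linear equation for $\Phi'$ with source $-(4-2a\Phi)E/v=-2jE/v^2$. By (\ref{symb}) its coefficients are as the maximum principle requires. The source is nonpositive before $t_0$, and $\Phi'=0$ initially. So $\Phi'\leq0$ at $t_0$.

Now $\Phi=q(n+\theta)/p\chi$, and
\[
\frac{2xq'}q=\theta-3,\qquad\frac{2xp'}p=s-1,\qquad\frac{2x\chi'}\chi=(s-1)\frac\theta s .
\]
Thus $2xs'=(1-s)(s-\theta)$, and $\Phi'\leq0$ means $2x\theta'\leq(n+\theta)(2+s-\theta/s)$. At the first zero of $H(t_0,\cdot)$ we have $\theta=s(3+s)$, and hence
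\begin{align*}
2xH'&\geq-(3+2s)(1-s)s(2+s)+n+s(3+s)\\
&=n-3s+5s^3+2s^4\ \geq\ 1-2/\sqrt5\ >\ 0 .
\end{align*}
This is impossible at a first zero. \done

\head{The thermal direction}
From now on $\eta=\partial_Bp^{\kappa,B}$. It solves $\cD\eta=0$ with initial value $(p+\chi)/2B$, so it is positive. Put
\[
b=-\eta'/\eta,\qquad[u]=\eta\,(u/\eta)'=u'+bu .
\]
The bracket annihilates $\eta$, which is the unstable direction of the flow.

\begin{lemma}\label{gauge}
(i) Let $u$ and $u'$ grow at most polynomially. If $[\cD u]\geq0$ at all times and $[u]\geq0$ at $t=0$, then $[u]\geq0$ at all times.

(ii) We have $[f]\leq0$, $[S]\leq-g^2$ and $0\leq b\leq q/p+g/\chi$.
\end{lemma}

\pfl On bounded time intervals, $r\eta=\partial_BM$ and its $r$--derivatives are bounded, and $\eta\geq ce^{-Ct}(1+x)^{-1/2}$ by comparison. Hence $b$ and $(xb)'$ are bounded there. For $Z=(u/\eta)'$ we compute
\[
(\cD u/\eta)'=Z_t-\cL_{N+4}Z+4axbZ'-\big(2p+2\chi-\gamma-4a(xb)'\big)Z=:\mathcal PZ .
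\]
The maximum principle gives (i).

Let $Z_1=(f/\eta)'$ and $Z_2=(v/\eta)'$. By (\ref{D}), (\ref{key}) and Lemma \ref{E},
\[
\mathcal PZ_1\leq(4\chi-\gamma)Z_1+4\omega Z_2,\qquad\mathcal PZ_2\leq2a\chi Z_1+(2a\omega-2)Z_2 .
\]
The coupling coefficients are bounded and nonnegative. Initially $f/\eta$ and $v/\eta$ are positive multiples of the decreasing function $(1/p+1/\chi)^{-1}$. So $Z_1,Z_2\leq0$ at all times, and (\ref{key}) gives $[S]\leq-g^2$.

The inequality $Z_2\leq0$ says that $b\leq-v'/v=q/p+g/\chi$. Finally, $\eta'$ is initially negative and solves a linear equation with source $-2(q+g)\eta\leq0$. Hence $b\geq0$. \done

\begin{lemma}\label{contract}
Fix $\kappa_1>1$. There is $c>0$, and for each $X$ a constant $C_X$, with the following property. If $1\leq\kappa\leq\kappa_1$ and $p^{\kappa,B}$ is critical up to time $T$, then
\[
[\kappa\,\partial_\kappa p^{\kappa,B}](T,x)\leq C_Xe^{-cT}\qquad(0\leq x\leq X).
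\]
\end{lemma}

\pfl By (\ref{crit}) at $t=0$, the pairs $(\kappa,B)$ lie in a compact set. So the bounds of Section \ref{S2} are uniform in $\kappa$, $B$ and $T$. By Lemma \ref{gauge}, (\ref{apriori}) and $2xq\leq p$, we have $b\leq C$ and $[xq]=q-xp''+bxq\leq C_1$.

Next we claim that $g\geq c_X>0$ on $[0,T]\times[0,X]$. For $t\leq1$ this follows from $g>0$ and compactness. Since $d<4$, Proposition \ref{lower} bounds $g(t,0)=3q(t,0)$ from below for all $t\leq T$. As $g'$ is locally bounded, $g$ is bounded below on a fixed neighborhood of $x=0$. By (\ref{g}), $g$ is a nonnegative supersolution of an equation with locally bounded coefficients. The weak Harnack inequality \cite{Li} proves the claim for $t\geq1$.

Fix an integer $m\geq\max(2,4/(d-2))$ and put $\epsilon_1=L^{-d}/(\gamma+1)$. For $c,\epsilon_2\in(0,1]$ let
\[
\Psi=e^{-ct}\,(xq-\epsilon_1f+\epsilon_2x^m).
\]
By (\ref{D}),
\[
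e^{ct}\cD\Psi=-\big(a-\epsilon_1(\gamma+c)\big)f-4\epsilon_1S-c\,xq+\epsilon_2R,
\]
where
\[
R=Vx^m-am(2m+N)x^{m-1},\qquad V=m(\gamma-4p)-2(p+\chi-1)-c .
\]
Lemma \ref{gauge}(ii) gives
\begin{equation}\label{super}
e^{ct}[\cD\Psi]\geq4\epsilon_1g^2-cC_1+\epsilon_2[R].
\end{equation}
The function $V$ is increasing in $x$, and $V\geq m(d-2)-3\geq1$ for $x\geq X_*$. So there is $X_1$, independent of $c$ and $\epsilon_2$, such that $R\geq0$ and $R'\geq1$ for $x\geq X_1$. There $[R]\geq1$, because $b\geq0$. On $[0,X_1]$ we have $[R]\geq-C$ and $g\geq c_{X_1}$. Choosing first $\epsilon_2$ and then $c$ small makes the right side of (\ref{super}) nonnegative for all $x$ and all $t\leq T$.

The function $\zeta=\kappa\,\partial_\kappa p^{\kappa,B}$ solves $\cD\zeta=0$ and equals $xq$ at $t=0$. So $[\Psi-\zeta]\geq0$ initially. Lemma \ref{gauge}(i), applied on $[0,T]$, gives $[\zeta]\leq[\Psi]$. Finally $[\Psi]\leq C_Xe^{-ct}$ on $[0,X]$. \done

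\head{Universality}
Let $p$ now be any critical regular solution. Since $p(0,\infty)=0$, we have $\tM(0,r)<r/5+C$. The function $(r/5+C)/(1-2\tau/5)$ is a supersolution of (\ref{burg}), and $\tau<1/2$. So $\tM\leq r/4+2C$, and there is $r_1$ with $\tM(\tau,r_1)<r_1/2$ for all $\tau$.

As $\kappa\to\infty$, $p^{\kappa,B}(0,\cdot)\to B/N$ in $C^1$ on compact sets. Since $q>0$, we can fix $\kappa_1$ so large that $p^{\kappa_1,2N}(0,X_*)>1$ and, for all $B\in[3N/4,2N]$,
\[
p^{\kappa_1,B}(0,\cdot)-p(0,\cdot)\ \text{ increases on }[0,r_1^2/2],\qquad p^{\kappa_1,B}(0,r_1^2/2)>1/2 .
\]
The magnetization $\tM^{\kappa_1,B}(\tau,r_1)$ is nondecreasing in $\tau$, so it stays above $r_1/2$. By Lemma \ref{sturm}(i), for these $B$ the difference $p^{\kappa_1,B}-p$ is of type $(-,+)$ on $r\leq r_1e^{\gamma t/2}$. By Lemma \ref{sturm}(ii), $p-p^{1,B}$ is of type $(-,+)$ for every $B$.

Fix $X\geq X_*$, take $T\in\T$ large, and let $x_0\in(0,X_*]$ be the point where $p(T,x_0)=1$. For $1\leq\kappa\leq\kappa_1$ define $B(\kappa)$ by
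\[
p^{\kappa,B(\kappa)}(T,x_0)=1 .
\]
By the persistence properties in Section \ref{S2}, the left side is below $1$ for small $B$ and above $1$ for large $B$. Its $B$--derivative is $\eta>0$. So $B(\kappa)$ exists, is unique and is smooth. Persistence also shows that $p^{\kappa,B(\kappa)}$ is critical up to time $T$. In particular $N\leq B(\kappa_1)<2N$.

Write $\pi_\kappa=p^{\kappa,B(\kappa)}(T,\cdot)$. Apply the two sign properties with $B$ slightly above and slightly below $B(1)$ and $B(\kappa_1)$. In the limit we get
\begin{equation}\label{sand}
\pi_1\leq p(T,\cdot)\leq\pi_{\kappa_1}\ \text{ on }[x_0,X],\qquad\pi_{\kappa_1}\leq p(T,\cdot)\leq\pi_1\ \text{ on }[0,x_0].
\end{equation}
The function $\delta=\kappa\,d\pi_\kappa/d\kappa$ vanishes at $x_0$ and differs from $\zeta(T,\cdot)$ by a multiple of $\eta$. By Lemma \ref{contract}, $\delta'+b\delta\leq C_Xe^{-cT}$, with $0\leq b\leq C$. Hence $\delta\leq C_X'e^{-cT}$ on $[x_0,X]$ and $\delta\geq-C_X'e^{-cT}$ on $[0,x_0]$. Integrating in $\kappa$ and using (\ref{sand}), we obtain
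\[
\sup_{[0,X]}|p(T,\cdot)-\pi_1|\leq C_X'e^{-cT}\ln\kappa_1 .
\]

Now $\pi_1$ comes from the sphere at some temperature. So it lies entirely above or entirely below $\hat p(T,\cdot)$, which tends to $p_*(0,\cdot)$. Every limit solution of $p$ is therefore ordered with $p_*$ at $t=0$, and equals $p_*$ by Lemma \ref{rigid}. This proves convergence.

Finally, a regular fixed point is critical, since otherwise $p(t,0)\to0$ or $x_0(t)\to\infty$. It therefore converges to $p_*$, and so equals $p_*$. \done

\section{Conclusions and Final Remarks}\label{S5}

The discrete recursion and its $L\downarrow1$ limit are the same viscous Hamilton--Jacobi equation (\ref{HJ}), with different viscosities. The inequalities (\ref{reg}) are preserved in both cases. They take over the roles of reflection positivity and the Lee--Yang property, whose absence was the obstacle to finite $N$ noted in \cite{MCG}. For spins on a sphere, Theorems \ref{phase}, \ref{gauss} and \ref{WF} cover all $N\geq1$, $L\geq1$ and $d>2$ with no further hypothesis.

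Some questions are not settled here. Uniqueness of $p_*$ is proved among regular fixed points only. Some restriction is necessary, since multicritical fixed points exist for $d<3$ \cite{F}. We have not checked that the fixed point of \cite{KW} satisfies (\ref{reg}); if it does, it is our $p_*$. We have not treated unbounded spins such as $|\varphi|^4$, nor the rate of convergence to $p_*$.

\end{document}
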